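# The Area Rule and Bodies of Minimum Wave Drag for the Three-Dimensional Steady Supersonic Euler Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The area rule and the optimality of the Sears–Haack body are classical statements of linearized supersonic aerodynamics. We derive both from the nonlinear Euler equations in three dimensions. First, for smooth wing–body configurations with a horizontal plane of symmetry and fuselage thickness $\varepsilon$, we construct the exact flow and prove that its drag is given by the formula of von Kármán and Hayes, with an explicit error. The estimate is uniform in the Mach number $M$ throughout the range $\varepsilon|\log\varepsilon|\ll\sqrt{M^2-1}\ll\varepsilon^{-1}$, and so includes Whitcomb's rule near the speed of sound. Second, we show that the same formula is an asymptotic lower bound for the drag of entropy solutions in a small-disturbance class that allows shocks, vorticity, and bodies of finite perimeter. It follows that the least drag of a slender body of length $L$ and volume $V$ in this class is asymptotic to $64\rho_\infty u_\infty^2V^2/(\pi L^4)$, and that the area distributions of minimizing sequences converge to that of Sears and Haack.

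**Key words.** Area rule, wave drag, Sears–Haack body, slender body, steady supersonic flow, Euler equations, entropy solutions, singular limit, $\Gamma$-convergence.

**AMS subject classifications.** 35Q31, 35L65, 35B25, 49Q10, 76J20

## 1. Introduction

This paper deals with the drag on a thin body in a steady supersonic stream of inviscid gas. According to linearized theory, the drag at zero lift depends only on the areas cut from the body by planes tangent to the Mach cones. This is the *area rule*. The same theory selects the *Sears–Haack body* as the slender body of least drag for given length and volume. We ask whether these two statements hold for the nonlinear equations.

The steady Euler equations for a polytropic gas with exponent $\gamma>1$ are
$$
\operatorname{div}(\rho\mathbf u)=0,\qquad \operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla p=0,\qquad \operatorname{div}\big(\rho(\tfrac12|\mathbf u|^2+\mathfrak h)\mathbf u\big)=0. \tag{1.1}
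$$
Here $\mathbf u=(u,v,w)$ is the velocity in the coordinates $(x,y,z)$, $\mathfrak h=\frac{\gamma p}{(\gamma-1)\rho}$ is the enthalpy, and $s=\frac1{\gamma-1}\log(p\rho^{-\gamma})$ is the entropy. We write $U=(\rho,\mathbf u,p)$. Units are chosen so that the body lies in $0\le x\le1$ and the incoming state is
$$
U_\infty=(1,\mathbf e_1,p_\infty),\qquad p_\infty=\frac1{\gamma M^2},\qquad M>1 .
$$
Set $\beta=\sqrt{M^2-1}$. Since the stream is supersonic, we consider the flow only for $x<2$.

**Definition 1.1.** Let $B\subset[0,1]\times\mathbb R^2$ be a bounded set of finite perimeter, with reduced boundary $\partial B$, outer normal $\mathbf n$, and surface measure $\sigma$. Let $\Omega=\{x<2\}\setminus B$. An *entropy solution past $B$* consists of a surface pressure $p_B\in L^\infty(\partial B)$ and a measurable function $U$ on $\Omega$ with values in a compact subset of $\{\rho>0,\,p>0\}$. It is required that $U=U_\infty$ for $x<-1$ and that, for all scalar $\phi$ and vector-valued $\Phi$ in $C^1_c(\{x<2\})$,
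$$
\int_\Omega\rho\mathbf u\cdot\nabla\phi=0,\qquad \int_\Omega\rho(\tfrac12|\mathbf u|^2+\mathfrak h)\mathbf u\cdot\nabla\phi=0, \tag{1.2}
$$
$$
\int_\Omega(\rho\mathbf u\otimes\mathbf u+pI):\nabla\Phi=-\int_{\partial B}p_B\,\mathbf n\cdot\Phi\,d\sigma,\qquad \int_\Omega\rho s\,\mathbf u\cdot\nabla\phi\le0\ \ \text{if }\phi\ge0 . \tag{1.3}
$$
Its *drag* is
$$
D=-\int_{\partial B}(p_B-p_\infty)\,n_x\,d\sigma .
$$

We next recall the linear drag. Our Fourier transform is $\hat f(\xi)=\int e^{-i\xi\cdot X}f(X)\,dX$. For a compactly supported measure $S$ on $\mathbb R$, von Kármán's integral is
$$
\mathcal W[S]=\frac1{4\pi}\int_0^\infty\tau^3|\hat S(\tau)|^2d\tau .
$$
For smooth $S$ it equals $-\frac1{4\pi}\iint S''(x)S''(x')\log|x-x'|\,dx\,dx'$. For a compactly supported measure $m$ on $\mathbb R^3$, let $S_\theta$ be its image under the map $x+\beta(y\cos\theta+z\sin\theta)$. Thus $S_\theta$ is the area distribution along a family of parallel Mach planes. Hayes's functional is
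$$
\mathcal D[m]=\frac1{2\pi}\int_0^{2\pi}\mathcal W[S_\theta]\,d\theta=\frac1{8\pi^2}\int_0^{2\pi}\!\!\int_0^\infty\tau^3\big|\hat m(\tau,\beta\tau\cos\theta,\beta\tau\sin\theta)\big|^2d\tau\,d\theta . \tag{1.4}
$$

For the area rule we make the following assumptions.

**(H₁)** The body is $B=\{|z|<h(x,y)\}$ with $h(x,y)=\varepsilon H(x,y/\varepsilon)$, where $0\le H\in C_c^\infty((0,1)\times\mathbb R)$ and
$$
\sup_x\sum_{|\alpha|\le8}\|\partial^\alpha H(x,\cdot)\|_{L^1(\mathbb R)}\le A .
$$
The function $H$ may depend on $\varepsilon$ and $M$.

**(H₂)** The parameters
$$
\mu=\beta\varepsilon,\qquad \kappa=\frac{M^2\varepsilon}{\beta},\qquad \Lambda=1+|\log\mu|
$$
satisfy $\kappa\Lambda\le c_*$.

The model case of (H₁) is a fuselage carrying a thin wing of comparable volume:
$$
h(x,y)=\varepsilon H_{\rm f}(x,y/\varepsilon)+\varepsilon^2H_{\rm w}(x,y),\qquad 0\le H_{\rm f},H_{\rm w}\in C^\infty_c((0,1)\times\mathbb R). \tag{1.5}
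$$
Condition (H₂) holds whenever $\varepsilon|\log\varepsilon|\ll\beta\ll\varepsilon^{-1}$. Up to the logarithm, this is the entire interval between the transonic and hypersonic similarity regimes $\beta\sim\varepsilon$ and $\beta\sim\varepsilon^{-1}$, in which linear theory is not expected to apply. As usual in thin-wing theory, we place the volume on the mean plane and set $m_h=2h(x,y)\,dx\,dy\otimes\delta_{z=0}$.

**Theorem 1.2 (Area rule).** *There are $c_*,C>0$, depending only on $\gamma$ and $A$, such that the following holds under* (H₁)–(H₂).

(i) (*Existence*) *There is an entropy solution past $B$ which is a potential flow, symmetric about $z=0$, and smooth up to the boundary in $\{z\ge h\}$. It satisfies*
$$
|\mathbf u-\mathbf e_1|+|p/p_\infty-1|\le C\kappa\sqrt\Lambda . \tag{1.6}
$$

(ii) (*Drag*) *The drag of this solution satisfies*
$$
\big|D-\mathcal D[m_h]\big|\le C\varepsilon^4\kappa\Lambda . \tag{1.7}
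$$

(iii) (*Wing–body combinations*) *In the case* (1.5), *let*
$$
S_{\rm f}(x)=2\int H_{\rm f}(x,y)\,dy,\quad S_{\rm w}(x)=2\int H_{\rm w}(x,y)\,dy,\quad S_{{\rm w},\theta}(x)=2\int H_{\rm w}(x-\beta y\cos\theta,y)\,dy .
$$
*Then, with constants depending only on $\gamma$, $H_{\rm f}$, and $H_{\rm w}$,*
$$
\frac D{\varepsilon^4}=\frac1{2\pi}\int_0^{2\pi}\mathcal W[S_{\rm f}+S_{{\rm w},\theta}]\,d\theta+O(\kappa\Lambda)=\mathcal W[S_{\rm f}+S_{\rm w}]+O(\beta+\kappa\Lambda). \tag{1.8}
$$

The first formula in (1.8) is the supersonic area rule of Hayes and Jones. The second is Whitcomb's rule: near the speed of sound, the drag depends only on the total normal cross-sectional area.

To discuss minimum drag we must admit rough bodies and flows with shocks. Fix $M>1$ and define
$$
\mathbf Q(U)=\rho\mathbf u\Big(\tfrac12|\mathbf u-\mathbf e_1|^2+\mathfrak h-\mathfrak h_\infty-p_\infty(s-s_\infty)\Big)-(p-p_\infty)\mathbf e_1,\qquad \eta=\mathbf Q\cdot\mathbf e_1 . \tag{1.9}
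$$
Because $M>1$, the function $\eta$ is comparable to $|U-U_\infty|^2$ near $U_\infty$; see Lemma 5.1. We measure the surface pressure by
$$
\Pi=\int_{\partial B}|p_B-p_\infty|\big(|n_x|+|y\,n_y|+|z\,n_z|\big)\,d\sigma .
$$

**Definition 1.3.** A sequence of bodies $B_k$, with volumes $V_k>0$ and entropy solutions $U_k$, is *admissible* if there are $R,c_0>0$ and a compact set $\mathcal K\subset\{\rho>0,\,p>0\}$ such that:

(a) $U_k$ takes values in $\mathcal K$;

(b) both $B_k$ and $\mathcal N_k=\{\eta(U_k)<c_0|U_k-U_\infty|^2\}$ lie in $[-1,\frac32]\times\{y^2+z^2\le R^2\}$;

(c) $\Pi_k+|\mathcal N_k|=o(V_k)$.

For example, let $B_k$ be the image of a fixed Lipschitz body under $(x,y,z)\mapsto(x,\varepsilon_ky,\varepsilon_kz)$ or $(x,y,z)\mapsto(x,y,\varepsilon_kz)$, with $\varepsilon_k\to0$. Then any entropy solutions for which $U_k\to U_\infty$ and $p_{B_k}\to p_\infty$ uniformly, at any rate, form an admissible sequence for large $k$. The exceptional sets $\mathcal N_k$ also leave room for small subsonic pockets behind detached shocks.

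**Theorem 1.4 (Minimum drag).** *Fix $M>1$.*

(i) (*Lower bound*) *Let $(B_k,U_k)$ be admissible. Suppose that $V_k^{-1}\mathbf 1_{B_k}$ converges weakly to a measure $m$ that is even in $y$ and in $z$. Then*
$$
\liminf_{k\to\infty}D_k/V_k^2\ge\mathcal D[m].
$$

(ii) (*Attainment*) *Let $m$ be a compactly supported probability measure on $[0,1]\times\mathbb R\times\{0\}$ that is even in $y$. Then there is an admissible sequence such that $V_k^{-1}\mathbf 1_{B_k}\rightharpoonup m$, the body $B_k$ lies within distance $o(1)$ of $\operatorname{supp}m$, and $D_k/V_k^2\to\mathcal D[m]$.*

(iii) (*Sears–Haack body*) *Let $(B_k,U_k)$ be admissible and slender, that is, $B_k\subset\{y^2+z^2\le r_k^2\}$ with $r_k\to0$. Then*
$$
\liminf_{k\to\infty}D_k/V_k^2\ge\frac{64}\pi ,
$$
*and the constant is sharp. If $D_k/V_k^2\to64/\pi$, then the cross-sectional areas of $B_k$, divided by $V_k$, converge weakly to*
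$$
S_*(x)=\frac{128}{3\pi}\big(x(1-x)\big)_+^{3/2}.
$$

Parts (i) and (ii) identify $\mathcal D$ as the $\Gamma$-limit of the normalized nonlinear drag on planar symmetric configurations. In dimensional variables, the minimum in (iii) is $64\rho_\infty u_\infty^2V^2/(\pi L^4)$. Two limitations should be noted. The bodies in Theorem 1.2 have cusped edges, so that no shock forms in the region considered. For bodies with conical tips or wedge-shaped edges we prove only the lower bound, and we do not construct their flows.

The linear theory begins with von Kármán and Moore [13], who represented the flow past a projectile as a superposition of conical flows with vertices along the axis. Haack [5] and Sears [17] minimized the resulting integral. Ward [18] treated general cross-sections, and Hayes [6] obtained (1.4). Whitcomb [19] found the near-sonic rule experimentally, and Jones [8] related it to Hayes's formula. These derivations assume that the linearization is valid. How the optimal shapes change under the Euler equations has been studied numerically, for instance in [16].

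Rigorous nonlinear work on three-dimensional supersonic flow past bodies has concentrated on the existence and stability of conical shocks; see [2, 14, 15]. Among the similarity laws, hypersonic similarity has been justified for planar potential flow [12] and for Radon measure solutions [9]. We know of no earlier derivation of the area rule from the nonlinear equations, and of no earlier sharp lower bound for the drag of three-dimensional weak solutions.

There are three difficulties. First, a slender body is not a small perturbation of a fixed domain. In cross-flow variables its boundary moves by an amount of order one, and the equation becomes a singular limit of low Mach number type, as in [10], with a logarithmically large energy. We show that this deformation adds only a source in divergence form, which radiates an amplitude $O(\mu\sqrt\Lambda)$. Second, the equation degenerates as $M\to1$ and as $M\to\infty$. We use weighted variables in which its coefficients are uniformly smooth. Third, entropy solutions have no regularity with which to linearize. We combine the relation between drag and entropy production, in the form of a relative entropy inequality [3, 4], with a duality argument. The test functions in that argument are exact linear waves, which play the part of the reversed flows of linear theory [7].

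In §2 we rescale the potential flow equation. In §3 we prove uniform estimates and construct the solution, and in §4 we compute its drag. The lower bound is proved in §5, and the minimization problem is solved in §6. Appendix A contains the proof of Lemma 2.2.

## 2. The Scaled Potential Flow Equation

In §§2–4, constants depend only on $\gamma$ and $A$. We take $c_*<1$, so that $\mu\le\kappa\le c_*$.

We look for a flow in $\{z>h\}$ of the form
$$
\mathbf u=\nabla\big(x+\varepsilon^2\psi(x,Y)\big),\qquad Y=(y,z)/\varepsilon,
$$
with
$$
\rho^{\gamma-1}=1-\tfrac{\gamma-1}2M^2(|\mathbf u|^2-1),\qquad p=p_\infty\rho^\gamma .
$$
A smooth flow of this form solves (1.1) as soon as it conserves mass, and it has constant entropy. Put
$$
P=(P_0,P_\perp)=(\mu\psi_x,\nabla_Y\psi),\qquad \mathbf u=(1+\varepsilon P_0/\beta,\ \varepsilon P_\perp),\qquad F(P)=\Big(\frac{\rho u-1}\mu,\ \rho P_\perp\Big).
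$$
Since $\int_{z>h}\phi_x=\int\phi\,h_x\,dx\,dy$, conservation of mass and the slip condition together read
$$
\int_{Y_2>H}F(P)\cdot(\mu\phi_x,\nabla_Y\phi)\,dx\,dY=-\int_{Y_2=H}\phi\,H_x\,dx\,dY_1 \tag{2.1}
$$
for all test functions $\phi$. The size of the nonlinearity is measured by the linear map
$$
\Xi(P)=\big(\kappa^2P_0/\mu,\ \kappa P_\perp\big)=(\kappa^2\psi_x,\ \kappa\nabla_Y\psi).
$$

**Lemma 2.1.** *There is $\delta_0>0$ such that $dF(P)=a(\Xi(P))$ for $|\Xi(P)|\le\delta_0$, where $a$ is a symmetric matrix with*
$$
a(0)=J:=\operatorname{diag}(-1,1,1).
$$
*All derivatives of $a$ are bounded independently of $M$ and $\varepsilon$. Moreover, $|\mathbf u-\mathbf e_1|+|p/p_\infty-1|\le C|\Xi(P)|$.*

*Proof.* Let $\vartheta=\beta^2/M^2\in(0,1)$ and write $\Xi=\Xi(P)$. Then
$$
u=1+\vartheta(1-\vartheta)\Xi_0,\qquad (v,w)=\sqrt{\vartheta(1-\vartheta)}\,\Xi_\perp,\qquad \zeta:=\rho^{\gamma-1}=1-(\gamma-1)\vartheta b,
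$$
where $b=\Xi_0+\frac12\vartheta(1-\vartheta)\Xi_0^2+\frac12|\Xi_\perp|^2$. The squared sound speed is $\zeta/M^2$, so
$$
\frac{\partial(\rho\mathbf u)}{\partial\mathbf u}=\rho\Big(I-\frac{M^2}\zeta\,\mathbf u\otimes\mathbf u\Big).
$$
Therefore, for $k,l\in\{1,2\}$,
$$
a^{00}=-\rho\Big(1+\frac{u^2-\zeta}{\vartheta\zeta}\Big),\qquad a^{0k}=a^{k0}=-\frac{\rho u\,\Xi_k}\zeta,\qquad a^{kl}=\rho\Big(\delta_{kl}-\frac{\vartheta\,\Xi_k\Xi_l}\zeta\Big).
$$
Finally,
$$
(u^2-\zeta)/\vartheta=2(1-\vartheta)\Xi_0+\vartheta(1-\vartheta)^2\Xi_0^2+(\gamma-1)b .
$$
Thus all entries are smooth in $(\Xi,\vartheta)$ for small $\Xi$ and $\vartheta\in[0,1]$. The last assertion follows from the same formulas. ∎

Consequently, for $n\ge1$,
$$
d^nF(P)[P^1,\dots,P^n]=d^{n-1}a(\Xi(P))\big[\Xi(P^1),\dots,\Xi(P^{n-1})\big]P^n. \tag{2.2}
$$
The left side is symmetric in its arguments, so any one of them may be placed last.

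We now flatten the boundary. Choose $\omega\in C_c^\infty([0,\infty))$, depending only on $A$, with $\omega(0)=1$ and $\|\omega'\|_\infty\|H\|_\infty\le\frac12$. For $Z\in\mathbb R^2_+=\{Z_2>0\}$ set
$$
\Theta=\omega(Z_2)H(x,Z_1),\qquad Y=(Z_1,Z_2+\Theta),\qquad j=1+\partial_2\Theta\in[\tfrac12,\tfrac32].
$$
From now on $\psi$ is a function of $(x,Z)$, and
$$
\partial=(\partial_x,\partial_1,\partial_2),\qquad\nabla=(\partial_1,\partial_2),\qquad \nabla_\mu=(\mu\partial_x,\partial_1,\partial_2).
$$
The operator $(\mu\partial_x,\nabla_Y)$ becomes $T\nabla_\mu$, where $TP=P-j^{-1}P_2\nabla_\mu\Theta$. Equation (2.1) is then equivalent to
$$
\nabla_\mu\cdot\tilde F=0\ \text{ in }\mathbb R^2_+,\qquad \tilde F_2=H_x\ \text{ on }Z_2=0,\qquad \tilde F:=jT^\top F(T\nabla_\mu\psi). \tag{2.3}
$$
We impose $\psi=0$ for $x\le0$.

The zeroth component of $\nabla_\mu\Theta$ carries a factor $\mu$. Hence
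$$
|\partial^\alpha T|\le C,\qquad |\Xi((\partial^\alpha T)P)|\le C|\Xi(P)|\qquad\text{for }|\alpha|\le6. \tag{2.4}
$$
The Jacobian of $\tilde F$ with respect to $\nabla_\mu\psi$ is the symmetric matrix $\tilde a=jT^\top aT$. We have $Te_0=e_0$. For $\xi=(0,\xi_\perp)$, we have $|(T\xi)_0|\le C\mu|\xi|$ and $|(T\xi)_\perp|\ge c|\xi|$. We can therefore fix $\delta>0$ so that, if $c_*$ is small and $|\Xi(\nabla_\mu\psi)|<\delta$, Lemma 2.1 applies and
$$
\tilde a^{00}\le-c,\qquad (\tilde a^{kl})_{k,l=1,2}\ge cI. \tag{2.5}
$$

We write $\|\cdot\|$ for the norm of $L^2(\mathbb R^2_+)$. The logarithm $\Lambda$ enters through the next lemma.

**Lemma 2.2.** *For $f\in C_c^\infty(\overline{\mathbb R^2_+})$ and $g\in L^1(\mathbb R)\cap L^2(\mathbb R)$,*
$$
\|f\|_{L^\infty}\le C\sqrt\Lambda\big(\mu\|f\|+\|\nabla f\|+\|\nabla^2f\|\big), \tag{2.6}
$$
$$
\Big|\int_{Z_2=0}gf\,dZ_1\Big|\le C\sqrt\Lambda\,\|g\|_{L^1\cap L^2}\big(\mu\|f\|+\|\nabla f\|\big). \tag{2.7}
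$$

## 3. Uniform Estimates and Construction of the Solution

For fixed parameters, local existence follows from Koch's theorem [11, Theorem 1.1], which is also restated in [1, Theorem A.1]. We need only the following special case.

**Proposition 3.1 (Koch).** *Let $O\subset\mathbb R^2$ be a bounded smooth domain with outer normal $\nu$, and let $\mathcal P\subset\mathbb R^3$ be an open neighborhood of $0$. Let $\mathbf F(x,Z,P)$ be smooth on $[0,3]\times\overline O\times\mathcal P$, with $\mathbf F(x,Z,0)=0$ and with a symmetric Jacobian in $P$ satisfying* (2.5). *Let $g$ be smooth on $[0,3]\times\partial O$ and vanish near $x=0$. Then the problem*
$$
\nabla_\mu\cdot\mathbf F(x,Z,\nabla_\mu\psi)=0\ \text{ in }O,\qquad \nu\cdot\mathbf F_\perp=g\ \text{ on }\partial O,\qquad \psi=\psi_x=0\ \text{ at }x=0
$$
*has a unique smooth solution on a maximal interval $[0,x_*)$. If $x_*<3$, then either $\nabla_\mu\psi$ leaves every compact subset of $\mathcal P$, or $\int_0^{x_*}\|\partial^2\psi\|_{L^\infty}dx=\infty$.*

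Take $\mathcal P=\{|\Xi(P)|<\delta\}$. Let $O\subset\mathbb R^2_+$ contain a large half-disc centered at the origin. Put $g=-H_x$ on the diameter of this half-disc and $g=0$ on the rest of $\partial O$.

We can write $\tilde F=\hat a\nabla_\mu\psi$, where $\hat a$ is an average of $\tilde a$ and so satisfies (2.5). The usual energy estimate on cones then shows that $\psi$ vanishes at distance more than $Cx/\mu$ from the support of $g$. If the half-disc is large enough, extension by zero gives a smooth solution of (2.3) with compact support in $Z$. The same estimate, applied to a difference, gives uniqueness among smooth solutions of (2.3) with $\nabla_\mu\psi\in\mathcal P$.

To continue the solution, define
$$
E(x)=\sum_{|\alpha|\le5}\|\nabla_\mu\partial^\alpha\psi\|,\qquad X(x)=\sum_{|\alpha|\le3}\|\Xi(\nabla_\mu\partial^\alpha\psi)\|_{L^\infty}.
$$

**Lemma 3.2.** *Suppose that $X<\delta$. Then $|\partial_x\tilde a|\le C$ and, for $1\le|\alpha|\le6$,*
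$$
\partial^\alpha\tilde F=\tilde a\,\nabla_\mu\partial^\alpha\psi+R_\alpha,\qquad |R_\alpha|\le C\sum_{\alpha'\le\alpha,\ \alpha'\ne\alpha}|\nabla_\mu\partial^{\alpha'}\psi| .
$$

*Proof.* The bound on $\partial_x\tilde a$ follows from Lemma 2.1 and (2.4). By the chain rule, $\partial^\alpha\tilde F$ is a sum of terms, each a bounded matrix times
$$
d^nF(T\nabla_\mu\psi)[P^1,\dots,P^n],\qquad P^l=(\partial^{\alpha_l'}T)\nabla_\mu\partial^{\alpha_l}\psi,\qquad \sum_l(\alpha_l+\alpha_l')\le\alpha .
$$
The terms with $n=0$ are $O(|\nabla_\mu\psi|)$. The only term in which some $\alpha_l$ equals $\alpha$ is $\tilde a\nabla_\mu\partial^\alpha\psi$. In each remaining term, order the arguments so that $|\alpha_n|$ is largest. Then $|\alpha_l|\le3$ for $l<n$, and hence $|\Xi(P^l)|\le C$ by (2.4). By (2.2), the term is $O(|\nabla_\mu\partial^{\alpha_n}\psi|)$. ∎

**Proposition 3.3.** *If $X<\delta$ on $[0,x_1]$ with $x_1\le2$, then on that interval*
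$$
E\le C\sqrt\Lambda,\qquad X\le C\kappa\sqrt\Lambda . \tag{3.1}
$$

*Proof.* The proof has three steps.

1. *Tangential derivatives.* Call $\alpha$ tangential if $\partial^\alpha$ does not contain $\partial_2$. Put
$$
E_{\rm t}^2=\sum_{\alpha\text{ tangential},\ |\alpha|\le5}\|\nabla_\mu\partial^\alpha\psi\|^2,\qquad \mathcal I(x)=\int_0^xE_{\rm t}^2 .
$$
Integration in $x$ gives $\|\nabla_\mu\partial^\alpha\psi\|\le C\sqrt{\mathcal I}$ for tangential $\alpha$ with $|\alpha|\le4$.

Now fix a tangential $\alpha$ with $1\le|\alpha|\le5$. Set
$$
f=\partial^\alpha\psi,\qquad P=\nabla_\mu f,\qquad G=\tilde aP+R_\alpha,\qquad g=\partial^\alpha H_x .
$$
Then $\nabla_\mu\cdot G=0$, and $G_2=g$ on the boundary. Multiplying by $f_x$ and integrating, we get
$$
\int\big(G_\perp\cdot\partial_xP_\perp-P_0\,\partial_xG_0\big)\,dZ=-\int_{Z_2=0}gf_x\,dZ_1 .
$$
The integrand on the left equals $G\cdot\partial_xP-\partial_x(P_0G_0)$. Since $\tilde a$ is symmetric, it can be written as
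$$
\partial_xe-\tfrac12(\partial_x\tilde a)P\cdot P-\partial_xR_\alpha\cdot P,\qquad e=\frac12\Big(\sum_{k,l=1}^2\tilde a^{kl}P_kP_l-\tilde a^{00}P_0^2\Big)+(R_\alpha)_\perp\cdot P_\perp .
$$
By Lemma 3.2, $\|R_\alpha\|\le C\sqrt{\mathcal I}$. Also $\partial_xR_\alpha=R_{\alpha+e_0}-(\partial_x\tilde a)P$, so $\|\partial_xR_\alpha\|\le CE_{\rm t}$.

Since $|\alpha|\ge1$, we have $\mu\|f\|+\|\nabla f\|\le CE_{\rm t}$. Integrating by parts in $x$ and using (2.7),
$$
\Big|\int_0^x\!\!\int_{Z_2=0}gf_x\Big|\le\Big|\int_{Z_2=0}gf\Big|+\int_0^x\Big|\int_{Z_2=0}g_xf\Big|\le C\sqrt\Lambda\,\big(E_{\rm t}+\sqrt{\mathcal I}\big).
$$
We integrate the energy identity, use (2.5), and sum over $\alpha$. This yields
$$
E_{\rm t}^2\le C\big(\sqrt{\mathcal I}\,E_{\rm t}+\mathcal I+\sqrt\Lambda\,E_{\rm t}+\sqrt{\Lambda\mathcal I}\big).
$$
Thus $E_{\rm t}^2\le C(\Lambda+\mathcal I)$, and Gronwall's inequality gives $E_{\rm t}\le C\sqrt\Lambda$.

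2. *Normal derivatives.* We claim that each component of $\nabla_\mu\partial^\alpha\psi$, $|\alpha|\le5$, has norm at most $CE_{\rm t}$. We use induction on $|\alpha|$ and, for fixed $|\alpha|$, on the total number $n$ of derivatives $\partial_2$ in that component.

If $n\le1$, the component is $1$ or $\mu$ times a quantity appearing in $E_{\rm t}$. If $n\ge2$, it is $1$ or $\mu$ times $\partial_2\partial^{\alpha'}\psi$, where $|\alpha'|=|\alpha|$ and $\alpha'_2=n-1\ge1$. Differentiating (2.3) gives
$$
\partial^{\alpha'}\tilde F_2=-\mu\,\partial^{\alpha'-e_2+e_0}\tilde F_0-\partial^{\alpha'-e_2+e_1}\tilde F_1 .
$$
By Lemma 3.2, this bounds $\tilde a^{22}\partial_2\partial^{\alpha'}\psi$ by terms of lower order and by terms of the same order with at most $n-1$ normal derivatives. Since $\tilde a^{22}\ge c$, the claim follows. Hence $E\le C\sqrt\Lambda$.

3. *Pointwise bounds.* Let $|\alpha|\le3$. Sobolev's inequality gives $\|\nabla\partial^\alpha\psi\|_{L^\infty}\le CE$, and (2.6) gives $\|\partial^\alpha\psi_x\|_{L^\infty}\le C\sqrt\Lambda\,E$. Therefore
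$$
X\le C(\kappa\sqrt\Lambda+\kappa^2\Lambda)\le C\kappa\sqrt\Lambda .\qquad∎
$$

*Proof of Theorem 1.2(i).* The function $X$ is continuous and vanishes at $x=0$. For small $c_*$, Proposition 3.3 improves the bound $X<\delta$ to $X\le\delta/2$. For fixed $\varepsilon$ and $M$, this bound also controls $\partial^2\psi$. Proposition 3.1 then gives $x_*>2$, and (3.1) holds on $[0,2]$. Lemma 2.1 and (2.4) yield (1.6).

Finally, we reflect the flow across $z=0$. Since $h\ge0$, we have $\nabla h=0$ wherever $h=0$. On that part of the plane the normal velocity vanishes, and the pressure terms from the two sides cancel. Thus (1.2)–(1.3) hold, with $p_B$ the trace of $p$. ∎

## 4. Asymptotic Behavior of the Drag

We first express the drag in terms of the waves crossing the plane $x=1$.

**Lemma 4.1.** $D=\varepsilon^4\big(1+O(\kappa\sqrt\Lambda)\big)\,\|\nabla_\mu\psi(1)\|^2$.

*Proof.* Let $q=p-p_\infty$. The field $\rho(u-1)\mathbf u+q\mathbf e_1$ is divergence free. Integrating over $\{0<x<1,\ z>h\}$ gives
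$$
D=2\iint q\,h_x\,dx\,dy=-2\int_{x=1,\ z>0}\big(\rho u(u-1)+q\big)\,dy\,dz .
$$
Put $\mathcal L(P)=-\varepsilon^{-2}(q+u-1)$. Bernoulli's relation $dq=-\rho\mathbf u\cdot d\mathbf u$ shows that $\nabla_P\mathcal L=F$. Moreover,
$$
\rho u(u-1)+q=\varepsilon^2(P_0F_0-\mathcal L).
$$
By Lemma 2.1 and Taylor's formula, $\mathcal L-P_0F_0=\frac12|P|^2(1+O(|\Xi(P)|))$. At $x=1$ we have $Y=Z$ and $T=I$. The result follows from (3.1). ∎

*Proof of Theorem 1.2(ii)–(iii).* There are five steps.

1. *Reduction to the wave equation.* Write $\tilde F=J\nabla_\mu\psi+f$, where $f=f^{\rm g}+f^{\rm n}$ and
$$
f^{\rm g}=(jT^\top JT-J)\nabla_\mu\psi,\qquad f^{\rm n}=jT^\top\big(F(T\nabla_\mu\psi)-JT\nabla_\mu\psi\big).
$$
These are the geometric and nonlinear remainders. Extend $\psi,f_0,f_1$ evenly and $f_2$ oddly in $Z_2$. Then (2.3) becomes
$$
\mu^2\psi_{xx}-\Delta\psi=\nabla_\mu\cdot f-2H_x\,\delta_{Z_2=0}\qquad\text{on }\mathbb R^2 .
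$$
Take the Fourier transform in $Z$. Write $\xi=\mu\tau\mathbf e$ with $\tau>0$ and $\mathbf e=(\cos\theta,\sin\theta)$, so that $d\xi=\mu^2\tau\,d\tau\,d\theta$. The function $\Psi=\mu\hat\psi_x+i|\xi|\hat\psi$ satisfies
$$
\Psi_x-i\tau\Psi=\partial_x\hat f_0+i\tau\,\mathbf e\cdot\hat f_\perp-2\mu^{-1}\hat H_x .
$$
Multiply by $e^{-i\tau x}$ and integrate over $0<x<1$. This gives
$$
e^{-i\tau}\Psi(1)=\Psi^H+\Psi^{\rm g}+\Psi^{\rm n},
$$
where the three terms come from $H$, $f^{\rm g}$, and $f^{\rm n}$. Since $\psi$ is real, Plancherel's theorem gives
$$
\|\Psi(1)\|^2_{L^2(\mathbb R^2)}=8\pi^2\|\nabla_\mu\psi(1)\|^2. \tag{4.1}
$$

2. *The main term.* Integrating by parts in $x$ and substituting $y=\varepsilon Z_1$,
$$
\Psi^H=-\frac{i\tau}{\mu\varepsilon^2}\,\hat m_h(\tau,\beta\tau\cos\theta,\beta\tau\sin\theta).
$$
Hence
$$
\|\Psi^H\|^2_{L^2}=8\pi^2\varepsilon^{-4}\mathcal D[m_h]. \tag{4.2}
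$$
By (H₁), $|\hat m_h|\le C\varepsilon^2(1+\tau)^{-3}$, so this quantity is bounded by $C$.

3. *The geometric term.* The matrix $jT^\top JT-J$ vanishes near $x=0$ and $x=1$. Together with its first three $x$-derivatives, it is bounded pointwise by $C\sum_{|\alpha|\le4}|\partial^\alpha\Theta|$, and this function is bounded in $L^2(dZ)$. By Cauchy–Schwarz and (3.1),
$$
\|\partial_x^kf^{\rm g}\|_{L^1(\mathbb R^2)}\le C\sqrt\Lambda\qquad\text{for }k\le3 .
$$
Integration by parts gives
$$
\Psi^{\rm g}=i\tau\int_0^1e^{-i\tau x}\big(\hat f^{\rm g}_0+\mathbf e\cdot\hat f^{\rm g}_\perp\big)\,dx,\qquad |\Psi^{\rm g}|\le C\sqrt\Lambda\,\tau(1+\tau)^{-3}.
$$
Since $d\xi=\mu^2\tau\,d\tau\,d\theta$, we obtain $\|\Psi^{\rm g}\|_{L^2}\le C\mu\sqrt\Lambda\le C\kappa\Lambda$.

4. *The nonlinear term.* By Lemma 2.1 and (3.1),
$$
\|f^{\rm n}\|+\|\partial_xf^{\rm n}\|\le CXE\le C\kappa\Lambda .
$$
One integration by parts gives
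$$
\Psi^{\rm n}=\int_0^1e^{-i\tau x}\,\partial_x\big(\hat f_0^{\rm n}+\mathbf e\cdot\hat f^{\rm n}_\perp\big)\,dx-e^{-i\tau}\,\mathbf e\cdot\hat f^{\rm n}_\perp(1).
$$
Thus $\|\Psi^{\rm n}\|_{L^2}\le C\kappa\Lambda$.

Combining these bounds with (4.1)–(4.2), we find
$$
\|\nabla_\mu\psi(1)\|^2=\varepsilon^{-4}\mathcal D[m_h]+O(\kappa\Lambda).
$$
Lemma 4.1 now gives (1.7).

5. *The case* (1.5). Here $H(x,Y_1)=H_{\rm f}(x,Y_1)+\varepsilon H_{\rm w}(x,\varepsilon Y_1)$, which satisfies (H₁) uniformly for $\varepsilon\le1$. In terms of two-dimensional Fourier transforms,
$$
\varepsilon^{-2}\hat m_h(\tau,\beta\tau\cos\theta,\beta\tau\sin\theta)=2\hat H_{\rm f}(\tau,\mu\tau\cos\theta)+2\hat H_{\rm w}(\tau,\beta\tau\cos\theta).
$$
Both transforms are Schwartz functions. The second term equals $\hat S_{{\rm w},\theta}(\tau)$. The first differs from $\hat S_{\rm f}(\tau)$ by $O(\mu(1+\tau)^{-3})$, and the second differs from $\hat S_{\rm w}(\tau)$ by $O(\beta(1+\tau)^{-3})$. Substitution in (1.4) proves (1.8). ∎

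## 5. The Lower Bound for Entropy Solutions

In this section $M$ is fixed, and $\nabla$ is the gradient in $(x,y,z)$. We consider one entropy solution that satisfies conditions (a)–(b) of Definition 1.3, with exceptional set $\mathcal N$. Constants may depend on $\gamma$, $M$, $\mathcal K$, and $c_0$. Put
$$
\tilde{\mathbf u}=\mathbf u-\mathbf e_1,\qquad q=p-p_\infty,\qquad q_B=p_B-p_\infty .
$$
We write $O_n$ for a quantity bounded by $C|U-U_\infty|^n$.

**Lemma 5.1.** *We have $\mathbf Q=O_2$ and, with $k_0=(\gamma-1)p_\infty/\gamma$,*
$$
2\eta=(u-1+q)^2+\beta^2q^2+v^2+w^2+k_0(s-s_\infty)^2+O_3. \tag{5.1}
$$
*Moreover, for test functions as in Definition 1.1,*
$$
\int_\Omega\big(\tilde{\mathbf u}\cdot\partial_x\Phi+q\operatorname{div}\Phi+O_2:\nabla\Phi\big)=-\int_{\partial B}q_B\,\mathbf n\cdot\Phi\,d\sigma, \tag{5.2}
$$
$$
\int_\Omega\big(\tilde{\mathbf u}+M^2q\,\mathbf e_1+O_2\big)\cdot\nabla\phi=\int_B\phi_x+(\gamma-1)M^2\int_{\partial B}q_Bn_x\phi\,d\sigma, \tag{5.3}
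$$
$$
\int_\Omega\mathbf Q\cdot\nabla\phi\ge\int_{\partial B}q_Bn_x\phi\,d\sigma\qquad\text{if }\phi\ge0. \tag{5.4}
$$

*Proof.* Regard $\mathfrak h$ as a function of $(p,s)$. Then $\mathfrak h_p=1/\rho$ and $\mathfrak h_s=p/\rho$. At $U_\infty$ we have $\mathfrak h_{pp}=-M^2$ and $\mathfrak h_{ss}=k_0$. Taylor's formula gives
$$
\mathfrak h-\mathfrak h_\infty-p_\infty(s-s_\infty)-q/\rho=\tfrac12M^2q^2+\tfrac12k_0(s-s_\infty)^2+O_3 .
$$
Therefore
$$
\mathbf Q=\tfrac12\big(|\tilde{\mathbf u}|^2+M^2q^2+k_0(s-s_\infty)^2\big)\mathbf e_1+q\tilde{\mathbf u}+O_3,
$$
which proves the first two assertions.

From the momentum identity subtract $\mathbf e_1$ times the mass identity, and apply the Gauss–Green formula to the constant $p_\infty$. This gives
$$
\int_\Omega(\rho\tilde{\mathbf u}\otimes\mathbf u+qI):\nabla\Phi=-\int_{\partial B}q_B\,\mathbf n\cdot\Phi\,d\sigma,
$$
and hence (5.2).

Combining the first component of this identity with (1.2), we obtain
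$$
\int_\Omega\mathbf G\cdot\nabla\phi=\int_{\partial B}q_Bn_x\phi\,d\sigma,\qquad \mathbf G:=\rho\mathbf u\big(\tfrac12|\tilde{\mathbf u}|^2+\mathfrak h\big)-q\mathbf e_1 .
$$
Since $\rho\mathfrak h=\gamma p/(\gamma-1)$ and $\gamma M^2p_\infty=1$,
$$
(\gamma-1)M^2\mathbf G=\mathbf e_1+\tilde{\mathbf u}+M^2q\,\mathbf e_1+O_2 .
$$
As $\int_\Omega\phi_x=-\int_B\phi_x$, this yields (5.3).

Finally, $\mathbf Q=\mathbf G-\mathfrak h_\infty\rho\mathbf u-p_\infty\rho(s-s_\infty)\mathbf u$. So (5.4) follows from the mass identity and the entropy inequality. ∎

Fix a smooth nonincreasing function $\varsigma(x)$ that equals $1$ for $x\le\frac32$ and $0$ for $x\ge\frac74$.

**Lemma 5.2.** *We have*
$$
0\le\int_\Omega|\varsigma'|\,\eta\le D\le\Pi,\qquad \int_{\Omega\cap\{x<7/4\}}|U-U_\infty|^2\le C(\Pi+|\mathcal N|). \tag{5.5}
$$

*Proof.* Outside $\mathcal N$ we have $|\mathbf Q|\le C_1\eta$. Let $\lambda(x)\ge0$ be smooth, nonincreasing, and zero near $x=2$. Let $b$ be smooth and nonincreasing, with $b=1$ on $(-\infty,0]$ and $b=0$ on $[1,\infty)$. Since $\mathbf Q=0$ for $x<-1$, we may insert in (5.4) the function
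$$
\phi=\lambda(x)\,b\big(\sqrt{y^2+z^2}+C_1x-r\big).
$$
For large $r$, the factor $b$ equals $1$ on $B\cup\mathcal N$. The terms containing $b'$ are then nonpositive, because $|\mathbf Q|\le C_1\eta$ on their support. Letting $r\to\infty$ and using monotone convergence outside $\mathcal N$, we get
$$
\int_\Omega|\lambda'|\,\eta\le-\int_{\partial B}q_Bn_x\lambda\,d\sigma .
$$
The choice $\lambda=\varsigma$ gives the first assertion, since $\eta\ge0$ for $x>\frac32$. For the second, take $\lambda'=-1$ on $[-1,\frac74]$ and use $\eta\ge c_0|U-U_\infty|^2-C\mathbf 1_{\mathcal N}$. ∎

By a *test wave* we mean a real smooth solution of
$$
\beta^2\chi_{xx}=\chi_{yy}+\chi_{zz}
$$
that is even in $y$ and in $z$, and is a Schwartz function of $(y,z)$ together with its $x$-derivatives, locally uniformly in $x$. Its energy
$$
\mathcal E[\chi]=\iint\big(\beta^2\chi_x^2+\chi_y^2+\chi_z^2\big)\,dy\,dz
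$$
does not depend on $x$.

**Proposition 5.3.** *For every test wave $\chi$ there is a constant $C_\chi$, independent of the body and the solution, such that*
$$
\Big|\int_B\chi_{xx}\Big|\le\sqrt{2\mathcal E[\chi]\,D}+C_\chi\big(\Pi+|\mathcal N|\big). \tag{5.6}
$$

*Proof.* We proceed in two steps.

1. Take $\phi=\varsigma\chi_x$ in (5.3) and $\Phi=\varsigma\nabla\chi$ in (5.2). This is justified by a cutoff, since $U-U_\infty$ vanishes for $x<-1$ and is square integrable on $\{x<\frac74\}$.

By (5.5), the $O_2$ terms contribute at most $C_\chi(\Pi+|\mathcal N|)$. Since $\chi$ is even in $y$ and in $z$, we have $|\chi_y|\le C_\chi|y|$ and $|\chi_z|\le C_\chi|z|$. Hence the surface integrals are at most $C_\chi\Pi$.

Now subtract (5.2) from (5.3). The terms containing the undifferentiated factor $\varsigma$ add up to
$$
\varsigma\,q\,\big(M^2\chi_{xx}-\chi_{xx}-\chi_{yy}-\chi_{zz}\big)=0 .
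$$
What remains is
$$
\int_B\chi_{xx}=\int_\Omega\varsigma'\big(\beta^2q\chi_x-v\chi_y-w\chi_z\big)+O\big(C_\chi(\Pi+|\mathcal N|)\big). \tag{5.7}
$$

2. Where $\varsigma'\ne0$ we have $\eta\ge c_0|U-U_\infty|^2$. There (5.1) gives $\beta^2q^2+v^2+w^2\le2\eta+C\eta^{3/2}$, and so
$$
(\beta^2q^2+v^2+w^2)^{1/2}\le\sqrt{2\eta}+C\eta .
$$
Since $\int|\varsigma'|\,dx=1$, Cauchy–Schwarz and (5.5) bound the integral on the right of (5.7) by $\sqrt{2D\,\mathcal E[\chi]}+C_\chi D$. As $D\le\Pi$, this proves (5.6). ∎

*Proof of Theorem 1.4(i).* Divide (5.6) by $V_k$ and let $k\to\infty$. By condition (c) of Definition 1.3, for every test wave with nonzero energy,
$$
\liminf_{k\to\infty}\frac{D_k}{V_k^2}\ge\frac{\big(\int\chi_{xx}\,dm\big)^2}{2\mathcal E[\chi]} . \tag{5.8}
$$
Let $\varphi\in C_c^\infty(\mathbb R^2\setminus\{0\};\mathbb C)$ be even in $\xi_1$ and in $\xi_2$. With $\tau=|\xi|/\beta$, set
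$$
\chi=\operatorname{Re}\int\varphi(\xi)\,e^{i(\tau x+\xi_1y+\xi_2z)}\,d\xi .
$$
This is a test wave, and
$$
\mathcal E[\chi]=4\pi^2\int|\xi|^2|\varphi|^2d\xi,\qquad \int\chi_{xx}\,dm=-\operatorname{Re}\int\tau^2\varphi(\xi)\,\overline{\hat m(\tau,\xi)}\,d\xi .
$$
The function $\hat m(\tau,\xi)$ is also even in $\xi_1$ and in $\xi_2$. Therefore the supremum over $\varphi$ of the right side of (5.8) equals
$$
\frac1{8\pi^2}\int\frac{\tau^4}{|\xi|^2}\,|\hat m(\tau,\xi)|^2\,d\xi=\mathcal D[m],
$$
whether this quantity is finite or infinite. ∎

## 6. Bodies of Minimum Drag

*Proof of Theorem 1.4(ii).* Contract $m$ toward $(\frac12,0,0)$ by a factor $\ell_k<1$, with $\ell_k\to1$. This multiplies $\mathcal D$ by $\ell_k^{-4}$. Then mollify in $(x,y)$ with an even probability kernel of sufficiently small support. This does not increase the modulus of the Fourier transform.

We obtain probability measures $m_k=2g_k\,dx\,dy\otimes\delta_{z=0}$, with $0\le g_k\in C_c^\infty((0,1)\times\mathbb R)$, such that
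$$
m_k\rightharpoonup m,\qquad \mathcal D[m_k]\le\ell_k^{-4}\mathcal D[m].
$$
Their supports lie within distance $o(1)$ of $\operatorname{supp}m$.

For fixed $k$, apply Theorem 1.2 to $h=\varepsilon^2g_k$. The volume is $V=\varepsilon^2$, and $m_h=\varepsilon^2m_k$. As $\varepsilon\to0$, estimate (1.7) gives $D/V^2\to\mathcal D[m_k]$. By (1.6), $U\to U_\infty$ uniformly. Hence, by (5.1), the set $\mathcal N$ is eventually empty, for a constant $c_0$ depending only on $\gamma$ and $M$. Moreover,
$$
\frac\Pi V\le2\sup|p-p_\infty|\iint\big(|\partial_xg_k|+|y\,\partial_yg_k|+g_k\big)\,dx\,dy\longrightarrow0 .
$$
Choosing $\varepsilon=\varepsilon_k$ sufficiently small, we get an admissible sequence with $V_k^{-1}\mathbf 1_{B_k}\rightharpoonup m$ and $\limsup D_k/V_k^2\le\mathcal D[m]$. Part (i) gives the reverse inequality. ∎

The next lemma is the result of Haack [5] and Sears [17], in the form we need.

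**Lemma 6.1.** *For every probability measure $S$ on $[0,1]$,*
$$
\mathcal W[S]=\frac{64}\pi+\mathcal W[S-S_*].
$$

*Proof.* We have $\int S_*=1$ and $\hat S_*(\tau)=O(|\tau|^{-5/2})$, so $\mathcal W[S_*]<\infty$. If $\mathcal W[S]=\infty$, both sides are infinite. We may therefore assume that $S\in H^{3/2}(\mathbb R)$.

The bilinear form associated with $\mathcal W$ is $\mathcal W(S_1,S_2)=\frac14\langle|\partial_x|^3S_1,S_2\rangle$. With $t=2x-1$, we have $S_*=\frac{16}{3\pi}(1-t^2)_+^{3/2}$. The classical identity
$$
\frac1\pi\,\mathrm{p.v.}\!\int_{-1}^1\frac{r\sqrt{1-r^2}}{t-r}\,dr=t^2-\frac12\qquad(|t|<1)
$$
gives $|\partial_t|(1-t^2)_+^{3/2}=-3(t^2-\frac12)$ on $(-1,1)$. Hence $|\partial_t|^3(1-t^2)_+^{3/2}=6$ there, and $|\partial_x|^3S_*=256/\pi$ on $(0,1)$. Consequently,
$$
\mathcal W(S_*,f)=\frac{64}\pi\int f\,dx\qquad\text{for }f\in C_c^\infty(0,1).
$$
By contraction and mollification, this extends to all $f\in H^{3/2}(\mathbb R)$ supported in $[0,1]$. Taking $f=S_*$ and $f=S-S_*$, we obtain $\mathcal W[S_*]=64/\pi$ and $\mathcal W(S_*,S-S_*)=0$. The lemma follows. ∎

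*Proof of Theorem 1.4(iii).* Every subsequence has a further subsequence along which $V_k^{-1}\mathbf 1_{B_k}$ converges weakly. The limit has the form $m=S\otimes\delta_{y=z=0}$, where $S$ is a probability measure on $[0,1]$. Such a measure $m$ is even in $y$ and in $z$, and $\mathcal D[m]=\mathcal W[S]$. By part (i) and Lemma 6.1, along this subsequence
$$
\liminf D_k/V_k^2\ge\frac{64}\pi+\mathcal W[S-S_*].
$$
This proves the lower bound. If $D_k/V_k^2\to64/\pi$, then every limit point $S$ equals $S_*$, so the whole sequence of normalized area distributions converges to $S_*$. Finally, part (ii) with $m=S_*\otimes\delta_{y=z=0}$ gives a slender admissible sequence that attains the constant. ∎

## Appendix A. Proof of Lemma 2.2

Extend $f$ to $\mathbb R^2$ by
$$
f(Z_1,-Z_2)=3f(Z_1,Z_2)-2f(Z_1,2Z_2)\qquad\text{for }Z_2>0 .
$$
The extension belongs to $H^2(\mathbb R^2)$. The $L^2$ norms of $f$, $\nabla f$, and $\nabla^2f$ each increase by at most a fixed factor.

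Since $\mu\le1$,
$$
\int_{\mathbb R^2}\frac{d\xi}{\mu^2+|\xi|^2+|\xi|^4}\le C\Lambda .
$$
Fourier inversion and Cauchy–Schwarz then give (2.6).

Similarly, by splitting the last integral below at $|\xi_1|=1$,
$$
\int_{\mathbb R^2}\frac{|\hat g(\xi_1)|^2}{\mu^2+|\xi|^2}\,d\xi=\pi\int_{\mathbb R}\frac{|\hat g(\xi_1)|^2}{\sqrt{\mu^2+\xi_1^2}}\,d\xi_1\le C\big(\Lambda\|g\|_{L^1}^2+\|g\|_{L^2}^2\big).
$$
Plancherel's theorem and Cauchy–Schwarz give (2.7). ∎
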